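\documentclass[a4paper,10pt]{article}
\usepackage[T1]{fontenc}
\usepackage{amssymb,amsthm,amsmath,a4wide}
\newtheorem{Theorem}{Theorem}
\newtheorem{Lemma}{Lemma}
\newtheorem{Proposition}{Proposition}
\newcommand{\Mod}[1]{\ (\mathrm{mod}\ #1)}
\newcommand{\sums}[1]{\sum_{\substack{#1}}}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\1}{\mathbf 1}

\begin{document}
\title{The ternary Goldbach problem in arithmetic progressions\\ beyond the square-root barrier}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study the equation $n=p_1+p_2+p_3$ with each prime in a prescribed class modulo $r$, without averaging over $n$ or over the classes. We prove that there is $\delta>0$ such that, for almost all $r\le N^{1/2+\delta}$, a weak form of the prime number theorem in progressions already implies solubility for all admissible classes and all odd $n\in[N,2N]$. It follows unconditionally that the equation is soluble for most moduli $r=r_1r_2$ of size $N^{1/2+\delta}$ with $r_1$ close to $N^{1/10}$, and for almost all $r\le N^{1/2}/\log^{O(1)}N$. The exponent known before was $1/4$. The main tool is a majorant for the primes which has mass less than $3$ and is Fourier uniform in every reduced class, for almost all moduli up to $N^{1/2+\delta}$.
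\end{abstract}

\section{Introduction}

\subsection{Statements of results}

We consider Vinogradov's three primes theorem with the summands in arbitrary residue classes to a large modulus. Call $r$ \emph{$N$-good} if, for every odd $n\in[N,2N]$ and all $b_1,b_2,b_3$ with $(b_1b_2b_3,r)=1$ and $b_1+b_2+b_3\equiv n\Mod r$, there are primes $p_i\equiv b_i\Mod r$ such that
\[
n=p_1+p_2+p_3 .
\]
For this it is necessary that the classes contain primes. Put
\[
E_d(x):=\max_{t\le x}\max_{(h,d)=1}\Big|\pi(t;d,h)-\frac{\pi(t)}{\phi(d)}\Big| .
\]
Our main result says that, in a range extending past $N^{1/2}$, it is almost always enough to count the primes in residue classes with a small constant relative error.

\begin{Theorem}\label{th_main}
There are absolute constants $\delta,c>0$ and $W_0\in\mathbb N$ with the following property. Let $N$ be large and $R\le N^{1/2+\delta}$. Then, with $O(RN^{-c})$ exceptions, every $r\le R$ for which
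\begin{equation}\label{eq_hyp}
E_{W_0r}(2N)\le c\,\frac{\pi(N)}{\phi(W_0r)}
\end{equation}
is $N$-good.
\end{Theorem}

No factorization of $r$ is required, and the exceptional set is small even compared with the set of prime moduli. Maynard \cite{May} has proved estimates like (\ref{eq_hyp}) beyond $N^{1/2}$ for moduli with one convenient factor. This gives an unconditional result past the square-root barrier.

\begin{Theorem}\label{th_beyond}
Let $\delta>0$ be sufficiently small and $N\ge N_0(\delta)$. Put $R_1=N^{1/10-7\delta}$ and $R_2=N^{2/5+8\delta}$, so that $R_1R_2=N^{1/2+\delta}$. Then $r_1r_2$ is $N$-good for all but $O(\delta R_1R_2)$ pairs $r_1\sim R_1$, $r_2\sim R_2$. The implied constant is absolute.
\end{Theorem}

Using the Bombieri--Vinogradov theorem instead, we get the following.

\begin{Theorem}\label{th_BV}
Let $A>0$ and $R\le N^{1/2}/\log^BN$, where $B$ is large enough in terms of $A$. Then all but $O(R/\log^AN)$ integers $r\le R$ are $N$-good.
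\end{Theorem}

Liu and Zhan \cite{LZ} treated all triples of classes for almost all $r\le N^{1/8-\epsilon}$, and the work of Shao and Ter\"av\"ainen \cite{ST} gives the exponent $1/4$. Salmensuu \cite{Sal} reached $1/2$, but only for almost all values of one of the classes. These papers give asymptotic formulae, whereas our method gives only a lower bound for the number of solutions.

\begin{center}
\begin{tabular}{l||c|c|c||c|c}
 & \cite{LZ} & \cite{ST} & \cite{Sal} & Theorem \ref{th_BV} & Theorem \ref{th_beyond}\\ \hline
Average over one class & - & - & x & - & -\\
Factorable moduli only & - & - & - & - & x\\ \hline
Exponent & $1/8$ & $1/4$ & $1/2$ & $1/2$ & $1/2+\delta$
\end{tabular}
\end{center}

For comparison, we also record what the generalized Riemann hypothesis gives. It stops short of $N^{1/2}$. In \cite{Sal} the second assertion below is stated with the exponent $1/4$.

\begin{Theorem}\label{th_GRH}
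Assume GRH, and let $N$ be large. Then every $r\le N^{1/2}/\log^7N$ is $N$-good. Moreover, uniformly for such $r$ and for $(b_1b_2,r)=1$, all but $o(N/r)$ even $n\le N$ with $n\equiv b_1+b_2\Mod r$ are of the form $p_1+p_2$ with $p_i\equiv b_i\Mod r$.
\end{Theorem}

\textbf{Remark.} We do not prove (\ref{eq_hyp}) for almost all $r\le N^{1/2+\delta}$, so Theorem \ref{th_beyond} is limited to special moduli. By Theorem \ref{th_main}, any level of distribution greater than $1/2$ for the primes would remove this limitation. We do not treat the binary problem beyond $N^{1/2}$, and our value of $\delta$ is very small.

\subsection{Notation}

We write $e(x)=e^{2\pi ix}$, $\|x\|$ for the distance to the nearest integer, $n\sim N$ for $N\le n<2N$, and $[N]=\{1,\dots,\lfloor N\rfloor\}$. Euler's constant is $\gamma_0$. Dirichlet convolution is denoted by $*$. A bound containing $X^\epsilon$ is claimed for every $\epsilon>0$. For finitely supported $f:\Z\to\mathbb C$ and $h\in\Z^k$ we put
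\[
\widehat f(\theta)=\sum_xf(x)e(\theta x),\qquad
\Delta_hf(x)=\prod_{\omega\in\{0,1\}^k}\mathcal C^{|\omega|}f(x+\omega\cdot h),\qquad
\|f\|_{U^k}^{2^k}=\sum_{x,h}\Delta_hf(x),
\]
where $\mathcal C$ is complex conjugation, and $\|f\|_{U^k[N]}=N^{-(k+1)/2^k}\|f\|_{U^k}$. If $F$ is periodic, then $F_{r,b}(\theta)$ denotes the mean value of $F(rk+b)e(-\theta k)$ over $k\in\mathbb N$.

\subsection{Outline}

We apply Fourier analysis inside the progression, as in \cite{Sal}, and use the transference principle of Matom\"aki, Maynard and Shao \cite{MMS}, which builds on work of Green \cite{Gr}. It requires a Fourier uniform majorant in which the primes have relative density greater than $1/3$. Most of the paper is devoted to its construction.

\begin{Theorem}\label{th_tech}
There are absolute constants $\kappa,\delta\in(0,1)$ with the following property. For every $\eta>0$ there are $W\in\mathbb N$, $c>0$ and, for all large $X$, a function $\nu:[X]\to[0,\infty)$ such that $\nu(p)\ge1$ for all primes $p>X^{1/4}$ in $[X]$ and the following holds. If $R\le X^{1/2+\delta}$, then for all but $O_\eta(RX^{-c})$ multiples $r\sim R$ of $W$ we have
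\[
\Big|\sums{n\in I\\ n\equiv b\Mod r}\Big(\nu(n)-\frac{(3-\kappa)\,r}{\phi(r)\log X}\Big)e(\alpha n)\Big|\le\frac{\eta X}{\phi(r)\log X}
\]
for all $b$ coprime to $r$, all $\alpha\in\R$ and all intervals $I\subset[1,X]$.
\end{Theorem}

At $r=X^{1/2}$ and $\alpha=0$, the classical Brun--Titchmarsh constant is $4$, and Iwaniec's constant \cite{Iw} is $16/5$. Neither is small enough.

The function $\nu$ is a sum of convolutions $a*f$, with $a$ supported on $m\sim M<R$. For fixed $m$, we have to sum $f$ against a linear phase over the class $b\overline m\Mod r$, which has about $H=X/(MR)$ elements in the relevant range. A proportion $M/R=X/(R^2H)$ of all classes occurs in this way. So $b$ and $\alpha$ disappear from the problem if we can show that a smaller proportion of the classes carries a large Fourier coefficient of $f$. A fourth moment of the Fourier transform cannot give a proportion below $1/H$, because of its diagonal terms. This is the square-root barrier. For the sixth moment the diagonal terms have size $1/H^2$, and we are led to six-point correlations of $f$.

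For type I sums we estimate these correlations by counting lattice points, in the spirit of Daniel \cite{Dan}. This gives the linear sieve the level $X^{2/3-O(\delta)}$, and hence the constant $3+O(\delta)$. To get below $3$ we remove some of the composite numbers counted by the sieve, a device that goes back to Iwaniec and Jutila \cite{IJ}. For this we need a power saving for the $U^5$ norm of a type II sum. Qualitative results of this kind appear in \cite{FH}. We use a degree-lowering argument, a strategy due to Peluse and Prendiville \cite{PP}.

Section \ref{sec_major} deals with the structured part of the divisor sums, and Section \ref{sec_minor} with the rest. Theorem \ref{th_tech} is proved in Section \ref{sec_majorant}, and the other theorems in Section \ref{sec_proofs}.

\section{Auxiliary lemmas}

\begin{Lemma}\label{le_farey}
For $L,Q\ge1$ and $\alpha\in\R$,
\[
\sum_{q\sim Q}\ \sums{a\Mod q\\(a,q)=1}\min\big(L,\|\alpha+a/q\|^{-1}\big)\ll L+Q^2\log2Q .
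\]
\end{Lemma}
\begin{proof}
The fractions are $(2Q)^{-2}$-separated modulo $1$.
\end{proof}

\begin{Lemma}\label{le_gowers}
Let $k\ge2$.

(a) We have $|\sum_{x,h}\prod_{\omega\in\{0,1\}^k}\mathcal C^{|\omega|}f_\omega(x+\omega\cdot h)|\le\prod_\omega\|f_\omega\|_{U^k}$. The norm $\|f\|_{U^k}$ does not increase if $f$ is multiplied by $e(\theta x)$ or by the indicator of a residue class. Multiplication by the indicator of an interval of length at most $N$ increases it by a factor $O(\log 2N)$.

(b) If $|g_i|\le1$ and $g_i(t_1,\dots,t_k)$ does not depend on $t_i$, then, averaging over a product of finite sets,
\[
\Big|\mathbb E_tF(t)\prod_{i\le k}g_i(t)\Big|^{2^k}\le\mathbb E_{t^0,t^1}\prod_{\omega\in\{0,1\}^k}\mathcal C^{|\omega|}F(t_1^{\omega_1},\dots,t_k^{\omega_k}).
\]

(c) If $p$ is prime, $|f_i|\le1$ on $\Z/p\Z$ and $h_1\not\equiv h_i\Mod p$ for $2\le i\le6$, then the mean of $\prod_{i\le6}f_i(n+rh_i)$ over $n,r\in\Z/p\Z$ is bounded by the normalized norm $\|f_1\|_{U^5(\Z/p\Z)}$.
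\end{Lemma}
\begin{proof}
These are standard consequences of the Cauchy--Schwarz inequality, see \cite[Chapter 11]{TV}. The claims about indicators follow by Fourier expansion and the triangle inequality.
\end{proof}

\begin{Lemma}\label{le_sieve}
(a) Let $z_1\ge2$ and $s\ge1$. There are weights $|\lambda^0(d)|\le1$, supported on squarefree $d\le z_1^s$ with all prime factors below $z_1$, such that $\lambda^0*1$ majorizes the indicator of the integers without prime factors below $z_1$, and for every $r$
\[
\sum_{(d,r)=1}\frac{\lambda^0(d)}d\le(1+O(e^{-s}))\prod_{p<z_1,\ p\nmid r}\Big(1-\frac1p\Big).
\]

(b) Let $\Pi=\prod_{z_1\le p<z}p$, where $z>z_1\to\infty$. The sum of $\mu(d)/d$ over the divisors $d=p_1\cdots p_j$ of $\Pi$, $p_1>\dots>p_j$, with $p_1\cdots p_{i-1}p_i^3<z^3$ for all odd $i\le j$, is at most $(\frac23e^{\gamma_0}+o(1))\log z_1/\log z$. There are also weights $|\lambda^-(d)|\le1$, supported on $d\mid\Pi$ with $d\le z^3$, such that $(\lambda^-*1)(n)\le\1_{(n,\Pi)=1}$ and $\sum\lambda^-(d)/d\asymp\log z_1/\log z$.
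\end{Lemma}
\begin{proof}
Part (a) is the fundamental lemma \cite[Lemma 6.3]{IK}. Part (b) is the linear sieve with sifting variable $3$, see \cite[Chapters 11 and 12]{FI}.
\end{proof}

\begin{Lemma}\label{le_transfer}\textbf{(Transference principle)}
Let $\epsilon>0$ and $K\ge1$. There is $\eta>0$ such that the following holds for large $L$. Suppose that each of $f_1,f_2,f_3:[L]\to[0,\infty)$ satisfies
\begin{enumerate}
\item[(i)] the mean of $f_i$ on every progression in $[L]$ of length at least $\eta L$ is at least $1/3+\epsilon$;
\item[(ii)] $f_i\le\nu_i$ for some $\nu_i:[L]\to[0,\infty)$ with $\|\widehat{\nu_i}-\widehat{\1_{[L]}}\|_\infty\le\eta L$;
\item[(iii)] $\int_0^1|\widehat{f_i}|^{5/2}\le KL^{3/2}$.
\end{enumerate}
Then $\sum_{k_1+k_2+k_3=L}f_1(k_1)f_2(k_2)f_3(k_3)\gg_\epsilon L^2$.
\end{Lemma}
\begin{proof}
This is a special case of \cite[Proposition 3.1]{MMS}.
\end{proof}

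The next lemma is a restriction estimate of the type proved in \cite{Gr,GT}. Our modulus may exceed the length, so we include a proof. Like Ramar\'e \cite{Ram}, we use the large sieve.

\begin{Lemma}\label{le_restr}
Let $X^{1/3}\le L\le X$ and $(b,r)=1$. Let $0\le f\le\frac{\phi(r)}r\log X$ be supported on those $k\in[L]$ for which $rk+b$ is a prime greater than $X^{1/4}$. Then $\int_0^1|\widehat f|^{5/2}\ll L^{3/2}$, with an absolute constant.
\end{Lemma}
\begin{proof}
The Brun--Titchmarsh inequality gives $\sum f\ll L$. Let $\theta_1,\dots,\theta_J$ be $1/L$-separated points with $|\widehat f(\theta_j)|\ge\lambda L$, and put $z=L^{1/10}$. For each pair $i\ne j$, at most one reduced fraction with denominator at most $z^2$ lies at distance less than $1/L$ from $\theta_i-\theta_j$. If it exists, its denominator exceeds $1$, and we select a prime factor of it. Let $E$ be the product of the selected primes, so that $\phi(E)/E\gg1/\log2J$.

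The points $\theta_j+a/q$ with $q\le z$, $(q,rE)=1$ and $(a,q)=1$ are then $1/L$-separated. For $p\le z$ with $p\nmid r$, the support of $f$ misses a class modulo $p$. So Montgomery's inequality \cite{Mon} gives $\sum_{(a,q)=1}|\widehat f(\theta+a/q)|^2\ge\mu^2(q)|\widehat f(\theta)|^2/\phi(q)$ for these $q$. By the large sieve,
\[
J\lambda^2L^2\,\frac{\phi(rE)}{rE}\log z\le J\lambda^2L^2\sums{q\le z\\(q,rE)=1}\frac{\mu^2(q)}{\phi(q)}\ll L\sum f^2\ll L^2\frac{\phi(r)}r\log X .
\]
Hence $J\ll\lambda^{-2}\log2J$, and so $J\ll\lambda^{-9/4}$. Thus the set where $|\widehat f|\ge\lambda L$ has measure $O(\lambda^{-9/4}/L)$, and we integrate over $\lambda\ll1$.
\end{proof}

\section{Major arcs}\label{sec_major}

In this section and the next, $\delta$ is a sufficiently small positive constant and
\begin{equation}\label{eq_R}
X^{1/2-\delta}\le R\le X^{1/2+\delta}.
\end{equation}
All coefficient sequences are real, supported on $[X]$, and bounded by $O(X^\epsilon)$.

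Call a periodic function $F$ \emph{negligible} if, for some fixed $c>0$,
\begin{gather}
\sum_{r\sim R}\ \max_{(b,r)=1}\ \sup_{\alpha\in\R,\ I\subset[1,X]}\Big|\sums{n\in I\\ n\equiv b\Mod r}F(n)e(\alpha n)\Big|\ll X^{1-c},\label{N1}\\
F_{r,b}(a/q)\ll X^{-c}\qquad\text{for all }r\sim R,\ (b,r)=1,\ q\le X,\ a\in\Z.\label{N2}
\end{gather}
Here $I$ runs over intervals. Call $\lambda*1$ \emph{short} if $\lambda$ is supported on $d\ll X^{1-\delta}/R$. Call a function \emph{regular} if it is the sum of a short function and a negligible function. Our estimates are uniform, so we may add $\log^{O(1)}X$ regular functions.

For any sequence $\lambda$, and for $(a,q)=(b,r)=1$, we have
\begin{equation}\label{eq_coef}
|(\lambda*1)_{r,b}(a/q)|\le\sum_{q\mid d}\frac{|\lambda(d)|}d\ll\frac{X^\epsilon}q .
\end{equation}

\begin{Proposition}\label{pr_major}
Let $F$ be regular. There is $c>0$ such that, for all but $O(RX^{-c})$ integers $r\sim R$, all $b$ coprime to $r$, all $\alpha$ and all $I\subset[1,X]$,
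\[
\sums{n\in I\\ n\equiv b\Mod r}(F(n)-F_{r,b}(0))e(\alpha n)\ll\frac Xr\Big(\max_{\substack{1<q\le X^\delta\\(a,q)=1}}|F_{r,b}(a/q)|+X^{-c}\Big).
\]
\end{Proposition}
\begin{proof}
By (\ref{N1}) and (\ref{N2}) we may assume that $F$ is short. Put $L=X/R$. Expanding $F(rk+b)$ in a Fourier series, we bound the sum by
\[
\ll\sum_{1<q\ll LX^{-\delta}}\ \sums{a\Mod q\\(a,q)=1}|F_{r,b}(a/q)|\min\big(L,\|\alpha r+a/q\|^{-1}\big).
\]
By (\ref{eq_coef}) and Lemma \ref{le_farey}, the terms with $q\sim Q\ge X^\delta$ contribute $O(X^\epsilon(L/Q+Q))=O(LX^{\epsilon-\delta})$. Among the fractions with $q\le X^\delta$, at most one has $\|\alpha r+a/q\|<X^{-2\delta}/2$. The others contribute $O(X^{5\delta})$.
\end{proof}

Next we separate the small denominators from the large ones. For squarefree $q$ let
\[
\xi_q(x):=\prod_{p\mid q}\Big(\1_{p\mid x}-\frac1p\Big)=\frac1q\sums{a\Mod q\\(a,q)=1}e\Big(\frac{ax}q\Big).
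\]
If $\beta$ is supported on squarefree $v\le V$, then
\begin{equation}\label{eq_expand}
\beta*1=\sum_{q\le V}\gamma_q\xi_q,\qquad\gamma_q:=q\sum_{q\mid v}\frac{\beta(v)}v\ll X^\epsilon .
\end{equation}
The part of this sum with $q\le P$ equals $\beta'*1$, where $\beta'\ll X^\epsilon$ is supported on those $d\le P$ that divide an element of the support of $\beta$. Since $|\xi_q(x)|\le(q,x)/q$, every partial sum of (\ref{eq_expand}) is $O(X^\epsilon\tau(|x|))$ for $x\ne0$.

\begin{Lemma}\label{le_N2}
Let $P\ge X^\delta$ and $f=\sum_{P<q\le V}\gamma_q\xi_q$. Then $a*f$ satisfies (\ref{N2}) for every sequence $a$.
\end{Lemma}
\begin{proof}
Let $\theta$ have denominator $q_0\le X$. If $m\mid rk+b$, then $(m,r)=1$, $k=k_m+mj$ and $(rk+b)/m=b_m+rj$ with $(b_m,r)=1$. The mean over $j$ of $\xi_q(b_m+rj)e(-\theta mj)$ has modulus at most $1/q$, and it vanishes unless $q/(q,r)$ divides $q_0$. Hence $(a*f)_{r,b}(\theta)\ll X^\epsilon\tau(rq_0)P^{-1}\sum_m|a(m)|/m$.
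\end{proof}

\section{Minor arcs}\label{sec_minor}

Throughout this section $a$ is supported on $m\sim M$, where $1\le M\le X^{1/2-12\delta}$. We put
\[
N=X/M,\qquad H=\lceil N/R\rceil\ge X^{11\delta}.
\]

\subsection{A sixth moment}

For $f:\Z\to\R$ define
\[
\Phi(n,r):=\int_0^1\Big|\sum_{|j|\le H}f(n+rj)e(j\theta)\Big|^6d\theta,\qquad
\mathcal M(f):=\frac1{NRH^5}\sum_{r\sim R}\ \sums{n\in[N]\\(n,r)=1}\Phi(n,r).
\]

\begin{Lemma}\label{le_moment}
If $\mathcal M(f)\ll X^{\epsilon-4\delta}H^{-1}$, then $a*f$ satisfies (\ref{N1}).
\end{Lemma}
\begin{proof}
Let $S(r,t)$ be the supremum of $|\sum_{x\in I,\,x\equiv t\,(r)}f(x)e(\theta x)|$ over $\theta\in\R$ and intervals $I\subset[1,N]$. Take any $n\in[N]$ with $n\equiv t\Mod r$. Each of these sums runs over $x=n+rj$ with $j$ in an interval $J\subset[-H,H]$. Since $\|\widehat{\1_J}\|_{6/5}\ll H^{1/6}$, H\"older's inequality gives $S(r,t)^6\ll H\Phi(n,r)$. There are $\gg H$ choices of $n$, so
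\[
\sum_{r\sim R}\ \sums{t\Mod r\\(t,r)=1}S(r,t)^6\ll NRH^5\mathcal M(f).
\]
Let $b_r$ attain the maximum in (\ref{N1}). For fixed $r$ the classes $b_r\overline m$ with $m\sim M$ and $(m,r)=1$ are distinct, because $M\le R$. Therefore the left side of (\ref{N1}) is
\[
\ll X^\epsilon\sum_{r\sim R}\sums{m\sim M\\(m,r)=1}S(r,b_r\overline m)\ll X^\epsilon(RM)^{5/6}\big(NRH^5\mathcal M(f)\big)^{1/6}\ll X^{1+\epsilon}\Big(\frac RM\mathcal M(f)\Big)^{1/6}.
\]
Finally, $R/M\le HR^2/X\le HX^{2\delta}$.
\end{proof}

By orthogonality, $\Phi(n,r)=\sum_{h\in\mathcal H}\prod_{i\le6}f(n+rh_i)$, where
\[
\mathcal H:=\{h\in\Z^6: |h_i|\le H,\ h_1+h_2+h_3=h_4+h_5+h_6\}.
\]
Call $h$ \emph{degenerate} if it has at most four distinct entries. There are $O(H^3)$ degenerate tuples. Indeed, the defining equation is a nontrivial condition on the distinct entries unless each value occurs equally often on both sides, and then there are at most three values.

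\subsection{Type I sums}

\begin{Lemma}\label{le_lattice}
Let $1\le P\le V\le X$ and $f=\sum_{P<q\le V}\gamma_q\xi_q$. Then
\[
\mathcal M(f)\ll X^\epsilon\Big(\frac1{H^2}+\frac1{P^{3/2}}+\frac1{PH}+\frac{V^6}{NR}+\frac{V^2}N+\frac1R\Big).
\]
\end{Lemma}
\begin{proof}
We cannot simply drop the condition $(n,r)=1$, since pairs with a common factor near $P$ would contribute about $1/P$. So we first modify $f$. Put
\[
\xi_p(x,r):=\1_{p\mid x}-\frac1p-\1_{p\mid(x,r)},\qquad F(x,r):=\sum_{P<q\le V}\gamma_q\prod_{p\mid q}\xi_p(x,r).
\]
Then $F(x,r)\ll X^\epsilon\tau(|x|)$ for $x\ne0$, $F(0,r)\ll X^\epsilon V$ and $F(0,0)\ll X^\epsilon$. In $\mathcal M(f)$ we may replace $f(x)$ by $F(x,r)\1_{x\ne0}$, because every $x$ that occurs is coprime to $r$.

Fix a Schwartz function $\psi\ge\1_{[-2,2]}$ whose Fourier transform is supported in $[-1,1]$. By positivity, we now extend the sum to all $(n,r)\in\Z^2$ with the weight $\psi(n/N)\psi(r/R)$. Degenerate tuples contribute $O(X^\epsilon H^{-2})$. For the other tuples, at most two of the numbers $n+rh_i$ vanish when $(n,r)\ne(0,0)$. So removing $\1_{x\ne0}$ costs $O(X^\epsilon V^2/N)$. It remains to estimate, for nondegenerate $h$,
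\[
T(h):=\frac1{NR}\sum_{n,r}\psi\Big(\frac nN\Big)\psi\Big(\frac rR\Big)\prod_{i\le6}F(n+rh_i,r).
\]
Let $\mathfrak S(h)$ be the mean of the periodic function $\prod_iF(n+rh_i,r)$ on $\Z^2$.

\textbf{Step 1: Lattice points.} We claim that
\begin{equation}\label{eq_T}
T(h)\ll|\mathfrak S(h)|+X^\epsilon\Big(\frac{V^6}{NR}+\frac{V^2}N+\frac1R\Big).
\end{equation}
Multiplying out, $F(x,r)=\sum_{dg\le V}\gamma(d,g)\1_{d\mid x}\1_{g\mid(x,r)}$ with $\gamma(d,g)\ll X^\epsilon$. Fix six pairs $(d_i,g_i)$, and let $G$ be the least common multiple of the $g_i$. The divisibility conditions say that $(n,r)=G(n',r')$, where $(n',r')$ lies in the lattice
\[
\Gamma:=\{(n',r')\in\Z^2: d_i\mid G(n'+r'h_i)\text{ for }1\le i\le6\}.
\]
Its index $Y$ satisfies $GY\le\prod d_ig_i\le V^6$, and its dual is $\{(r',-n')/Y:(n',r')\in\Gamma\}$.

We apply Poisson summation. The zero frequencies add up to $(\int\psi)^2\mathfrak S(h)$. The remaining frequencies correspond to nonzero points $(n',r')\in\Gamma$ with
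\[
\ell(n',r'):=\max(|n'|R,|r'|N)\le GY\le V^6 ,
\]
and each of them contributes $\ll X^\epsilon(G^2Y)^{-1}\le X^\epsilon(G\,\ell(n',r'))^{-1}$ to $T(h)$.

Now fix the $g_i$ and $(n',r')$, and sum over the $d_i$. If no $n'+r'h_i$ vanishes, there are $O(X^\epsilon)$ choices. Otherwise $r'\ne0$, there are at most six values of $n'$ for each $r'$, and there are $O(X^\epsilon V^2)$ choices of the $d_i$. Since
\[
\sum_{0<\ell(n',r')\le V^6}\frac1{\ell(n',r')}\ll X^\epsilon\Big(\frac{V^6}{NR}+\frac1R\Big),\qquad
\sum_{0<|r'|\le V^6}\frac{V^2}{|r'|N}\ll X^\epsilon\frac{V^2}N,\qquad\sum_{g_1,\dots,g_6\le V}\frac1G\ll X^\epsilon,
\]
the claim (\ref{eq_T}) follows.

\textbf{Step 2: The mean value.} For nonempty $I\subset[6]$, let $A_p(I)$ be the mean of $\prod_{i\in I}\xi_p(n+rh_i,r)$. Let $I_0$ be the set of those $i$ for which $h_i$ differs from all other entries, so that $|I_0|$ is $6$ or $4$. We use the Chinese remainder theorem, and insert the factor $(q_i/P)^{1/4}\ge1$ for each $i\in I_0$. This gives
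\[
\mathfrak S(h)\ll X^\epsilon P^{-|I_0|/4}\prod_{p\le V}\Big(1+\sum_{I\ne\emptyset}p^{|I\cap I_0|/4}|A_p(I)|\Big).
\]
The function $\xi_p(n+rh_i,r)$ equals $1-1/p$ at the nonzero points of the line $n+rh_i\equiv0\Mod p$, and $-1/p$ elsewhere. Hence $A_p(I)=-p^{-2}$ if $|I|=1$. In general $A_p(I)\ll p^{t-|I|-1}$, where $t$ is the largest number of $h_i$, $i\in I$, in one class modulo $p$.

Let $g(h)$ be the greatest common divisor of the differences $h_i-h_j$. There are three kinds of primes.
\begin{itemize}
\item If $p$ divides no nonzero difference, then either $t=1$, or $t=2$ and $|I\cap I_0|=|I|-2$. The local factor is $1+O(1/p)$.
\item If $p$ divides a nonzero difference but $p\nmid g(h)$, then $t\le4$, since five congruent entries force the sixth. As $t-|I|-1+|I|/4\le t/4-1$, the local factor is $O(1)$.
\item If $p\mid g(h)$, the same inequality shows that the local factor is $O(p^{1/2})$.
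\end{itemize}
Thus $\mathfrak S(h)\ll X^\epsilon g(h)^{1/2}P^{-|I_0|/4}$. The number of $h\in\mathcal H$ with $g(h)=g$ is $O(H^5/g^4)$ for $|I_0|=6$ and $O(H^4/g^3)$ for $|I_0|=4$. So the sum of $H^{-5}|\mathfrak S(h)|$ over nondegenerate $h$ is $O(X^\epsilon(P^{-3/2}+(PH)^{-1}))$.
\end{proof}

\begin{Proposition}\label{pr_I}\textbf{(Type I estimate)}
If $\beta$ is supported on squarefree $v\le V:=X^{1/6-\delta}$, then $a*\beta*1$ is regular.
\end{Proposition}
\begin{proof}
Split (\ref{eq_expand}) at $P=HX^{-\delta}$. The part with $q\le P$ gives a short function, since $MP\ll X^{1-\delta}/R$. Let $f$ be the other part. We may assume that $P\le V$, so that $H\le X^{1/6}$. We have $H\ge X^{11\delta}$ and $NR\gg HR^2\ge HX^{1-2\delta}$. So each term in Lemma \ref{le_lattice} is $O(X^{\epsilon-4\delta}H^{-1})$. By Lemmas \ref{le_N2} and \ref{le_moment}, $a*f$ is negligible.
\end{proof}

\subsection{Type II sums}

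\begin{Lemma}\label{le_lower}\textbf{(Degree lowering)}
There are absolute constants $0<c_1<1<C_1$ such that the following holds for $k\in\{3,4,5\}$, large $N$ and $\log^{C_1}N\le U\le N^{1/C_1}$. Let $f=(\alpha*\beta)\1_{[N]}$, where $\alpha$ is supported on $u\sim U$ and $|\alpha|,|\beta|,|f|\le1$. If $\|f\|_{U^k[N]}\ge U^{-c_1}$, then $\|f\|_{U^{k-1}[N]}\ge U^{-C_1}$.
\end{Lemma}
\begin{proof}
We choose $c_1$ small and then $C_1\ge1/c_1$ large. Write $A\gtrsim B$ for $A\ge U^{-O(c_1)}B$, with an absolute implied constant. Put $Y=N/U$ and $f_{u,b}(y)=f(uy+b)$. We may assume that $\beta$ is supported on $[Y]$.

\textbf{Step 1: A frequency that does not depend on $u$.} In the sum defining $\|f\|_{U^k}^{2^k}$ we open the convolution at the vertex $\omega=0$, so that $x=uy$. We fix $u$, the value $t=h_k$, and the classes of $h_1,\dots,h_{k-1}$ modulo $u$. What is left is a sum as in Lemma \ref{le_gowers}(a) of order $k-1$. The function at the vertex $0$ is $\beta(y)\overline{f(uy+t)}\1_{uy\le N}$. The others are bounded and supported on intervals of length $O(Y)$. Therefore
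\[
N^{k+1}\lesssim U^{k-1}Y^k\sum_{u\sim U}\sum_{|t|\le N}\big\|\beta\,\overline{f_{u,t}}\big\|_{U^{k-1}[Y]},
\]
where the cutoff $uy\le N$ was removed at the cost of $\log N\le U^{c_1}$. By H\"older's inequality, and then by Parseval's identity in each class $t\equiv b\Mod u$,
\[
UNY^k\lesssim\sum_{u\sim U}\sum_t\big\|\beta\,\overline{f_{u,t}}\big\|_{U^{k-1}}^{2^{k-1}}=\sum_{h\in\Z^{k-2}}\int_0^1|\widehat{\Delta_h\beta}(\theta)|^2\sum_{u\sim U}\sum_{0\le b<u}|\widehat{\Delta_hf_{u,b}}(\theta)|^2d\theta .
\]
Only $h\in[-Y,Y]^{k-2}$ contribute. Also $\int|\widehat{\Delta_h\beta}|^2\le Y$ and $\widehat{\Delta_hf_{u,b}}\ll Y$. Hence for $\gtrsim Y^{k-2}$ values of $h$ there is $\theta_h$ with
\begin{equation}\label{eq_theta}
\sum_{u\sim U}\sum_{0\le b<u}|\widehat{\Delta_hf_{u,b}}(\theta_h)|\gtrsim UN .
\end{equation}

\textbf{Step 2: This frequency lies on a major arc.} Fix such an $h$. With $x=uy+b$, (\ref{eq_theta}) becomes
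\[
\sum_{x,u}F(x,u)\Delta_{uh}f(x)\gtrsim UN,\qquad F(x,u):=g_u(x)e(\theta_hx/u)\1_{x\in[N]}\1_{u\sim U},
\]
where $g_u$ has period $u$ and modulus $1$. The function $\Delta_{uh}f(x)$ is a product of $l=2^{k-2}$ bounded functions of the forms $x+ua_i$, where $a_i\ll Y$.

Replace $(x,u)$ by $(x-\sum a_it_i,\,u+\sum t_i)$ and average over $t\in[U]^l$. The $i$th factor then does not depend on $t_i$, and only $O(UN)$ pairs $(x,u)$ contribute. By Lemma \ref{le_gowers}(b) and H\"older's inequality,
\[
\sum_{x,u}\mathbb E_{t^0,t^1}\prod_{\omega\in\{0,1\}^l}\mathcal C^{|\omega|}F\Big(x-\sum_ia_it_i^{\omega_i},\,u_\omega\Big)\gtrsim UN,\qquad u_\omega:=u+\sum_it_i^{\omega_i}.
\]
The terms with $t_i^0=t_i^1$ for some $i$ contribute $O(N)$, which can be ignored if $c_1$ is small. So there are $u,t^0,t^1$, with $t_i^0\ne t_i^1$ for all $i$ and $u_\omega\sim U$ for all $\omega$, for which the sum over $x$ has modulus $\gtrsim N$. Put
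\[
Q=\prod_\omega u_\omega,\qquad Z=Q\sum_\omega\frac{(-1)^{|\omega|}}{u_\omega}.
\]
Then $Z$ is an integer, and $Q,|Z|\le U^{O(1)}$. Moreover $Z\ne0$. Indeed, up to sign, $Z/Q$ is the integral of $l!\,(u+\sum s_i)^{-l-1}$ over the box with sides joining $t_i^0$ and $t_i^1$.

The sum over $x$ runs over an interval, and its terms are $e(\theta_hZx/Q)$ times a bounded function of period $Q$. Splitting into classes modulo $Q$, we see that it is $O(Q/\|Z\theta_h\|)$. Hence $\|Z\theta_h\|\le U^{O(1)}/N$.

\textbf{Step 3: Conclusion.} For each of our $h$, (\ref{eq_theta}) gives a pair $(u,b)$ with $|\widehat{\Delta_hf_{u,b}}(\theta_h)|\ge Y/U$. Rounding $\the\relax$%
$\theta_h$ to a multiple of $1/(100N)$ loses at most a factor $2$ here. By Step 2, there are then only $U^{O(1)}$ possible triples $(u,b,\theta_h)$ with $\theta_h\in[0,1]$. For the most popular one, say $(u,b,\theta)$,
\[
U^{-O(1)}Y^k\le\sum_{h\in\Z^{k-2}}|\widehat{\Delta_hf_{u,b}}(\theta)|^2\le\|f_{u,b}\|_{U^{k-1}}^{2^{k-1}}\le\|f\|_{U^{k-1}}^{2^{k-1}} .
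\]
The last two inequalities follow from Lemma \ref{le_gowers}(a).
\end{proof}

Fix positive numbers $y_3,y_4,y_5\notin\mathbb Q(\sqrt2)$ with
\[
y_3\le\frac1{100C_1},\qquad y_4\le\frac{c_1y_3}{4C_1},\qquad y_5\le\frac{c_1y_4}{4C_1},
\]
and put $\varpi_0=c_1y_5/10$. These are absolute constants, and $\delta$ is small in terms of them.

\begin{Proposition}\label{pr_II}\textbf{(Type II estimate)}
Assume that $M\ge X^{1/2-\varpi_0}$. For $k=3,4,5$ let $\alpha_k$ be supported on $u\sim U_k$, where $X^{y_k/2}\le U_k\le X^{y_k}$. Let $\beta$ be supported on $v\le X^{1/5}$. Assume that these four supports consist of squarefree numbers, and that elements of different supports are coprime. Then $a*\alpha_3*\alpha_4*\alpha_5*\beta*1$ is regular.
\end{Proposition}
\begin{proof}
Let $\alpha=\alpha_3*\alpha_4*\alpha_5$, which is supported on $u\ll X^{3/100}$. Splitting (\ref{eq_expand}) at $X^{1/10}$, write $\beta*1=\beta'*1+f_1$. By Proposition \ref{pr_I}, $a*(\alpha*\beta')*1$ is regular. By Lemma \ref{le_N2}, $a*\alpha*f_1$ satisfies (\ref{N2}). It remains to check the hypothesis of Lemma \ref{le_moment} for $f=(\alpha*f_1)\1_{[N]}$.

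Lemma \ref{le_farey} gives $\sum_{x\le L}f_1(x)e(\theta x)\ll X^\epsilon(LX^{-1/10}+X^{1/5})$ uniformly in $\theta$. Summing over $u$, and using $N\ge X^{1/2}$, we get $\|\widehat f\|_\infty\ll NX^{\epsilon-1/10}$. Thus $\|f\|_{U^2[N]}\ll X^{\epsilon-1/20}$.

We apply Lemma \ref{le_lower} to $X^{-\epsilon}f$ three times, using the factors $\alpha_5,\alpha_4,\alpha_3$ in turn. Since
\[
U_5^{-C_1}\ge U_4^{-c_1},\qquad U_4^{-C_1}\ge U_3^{-c_1},\qquad U_3^{-C_1}\ge X^{-1/100},
\]
the inequality $\|X^{-\epsilon}f\|_{U^5[N]}\ge U_5^{-c_1}$ would contradict the $U^2$ bound. Hence $\|f\|_{U^5[N]}\ll X^{\epsilon-5\varpi_0}$.

In $\mathcal M(f)$ we extend the sum to all $n\in\Z$. For a nondegenerate $h$, we work modulo a prime $p\sim100N$ and expand $\1_{r\sim R}$ in additive characters, at the cost of a factor $\log N$. A character in $r$ can be absorbed into two factors $f(n+rh_i)$, $f(n+rh_j)$ with $h_i\ne h_j$. Some entry of $h$ is not repeated, so Lemma \ref{le_gowers}(c) gives
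\[
\sum_{r\sim R}\sum_n\prod_{i\le6}f(n+rh_i)\ll N^2X^{\epsilon-5\varpi_0}.
\]
Therefore $\mathcal M(f)\ll X^\epsilon(H^{-2}+HX^{-5\varpi_0})$. This suffices, as $X^{11\delta}\le H\ll X^{\varpi_0+\delta}$.
\end{proof}

\section{The majorant}\label{sec_majorant}

In this section we prove Theorem \ref{th_tech}.

\subsection{Construction}

Let $\rho_i=\frac23\cdot2^{-i/2}$, and fix an odd $j\ge7$ with $\rho_{j-1}<y_5$. Put
\[
x_i=\rho_{i-1}-\rho_i\quad(1\le i<j),\qquad x_j=\tfrac25\rho_{j-1}.
\]
Since $1-2^{-1/2}<\frac13<\frac25<\sqrt2-1$, we have
\begin{equation}\label{eq_x}
\begin{gathered}
\tfrac29>x_1>\dots>x_j,\qquad x_1+x_2+x_3+x_4=\tfrac12,\\
x_1+\dots+x_{i-1}+3x_i<\tfrac23\quad(i<j),\qquad x_1+\dots+x_{j-1}+3x_j>\tfrac23 .
\end{gathered}
\end{equation}
Also $x_j<y_5$, and no $x_i$ equals any $y_k$. We now choose a small absolute constant $\varpi>0$, then an absolute constant $\delta$ that is small in terms of $\varpi$, and finally $s$ large in terms of $\eta$. Put
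\[
D=X^{2/3-20\delta},\qquad z=D^{1/3},\qquad z_0=X^{x_j-2\varpi},\qquad z_1=X^{\delta/s},\qquad\Pi=\prod_{z_1\le p<z}p .
\]

Let $\lambda^0$ be given by Lemma \ref{le_sieve}(a), so that it is supported on $d\le X^\delta$. Let $p^*$ denote the largest power of $2$ not exceeding $p$. Let $\mathcal D$ be the set of divisors $d=p_1\cdots p_l$ of $\Pi$, $p_1>\dots>p_l$, such that
\[
p_1^*\cdots p_{i-1}^*(p_i^*)^3<D\qquad\text{for all odd }i\le l,
\]
and let $\lambda^+=\mu\1_{\mathcal D}$. Iterating Buchstab's identity, as in any combinatorial sieve, gives
\begin{equation}\label{eq_buchstab}
(\lambda^+*1)(n)=\1_{(n,\Pi)=1}+B(n).
\end{equation}
Here $B(n)$ is the number of chains $p_1>\dots>p_l$ of odd length, formed from prime factors of $(n,\Pi)$ and ending with the least one, such that $p_1\cdots p_{l-1}\in\mathcal D$ and $p_1\cdots p_l\notin\mathcal D$.

We shall subtract a part of $B(n)$. Let $\chi_i$ be the indicator of the primes in $[X^{x_i-2\varpi},X^{x_i-\varpi}]$, and $\chi'_k$ that of the primes in $[X^{y_k-2\varpi},X^{y_k-\varpi}]$. These intervals are disjoint and lie in $[z_0,z)$. Let $\lambda^-$ be given by Lemma \ref{le_sieve}(b) with $z_0$ in place of $z$, and put
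\[
\lambda^2:=\chi_1*\dots*\chi_j*\chi'_3*\chi'_4*\chi'_5*\lambda^- .
\]
Then $(\lambda^2*1)(n)$ is at most the number of ways to write $n=p_1\cdots p_ju_3u_4u_5n'$, with the primes in their respective intervals and $n'$ free of prime factors in $[z_1,z_0)$. For $n\le X$ this number is bounded by an absolute constant. If it is positive, then the least prime factor $p$ of $(n,\Pi)$ lies in $[z_0,p_j]$. By (\ref{eq_x}), the chain $p_1,\dots,p_{j-1},p$ is then counted by $B(n)$.

It follows that, for a small absolute constant $\kappa_1>0$, the sequence $\lambda^1:=\lambda^+-\kappa_1\lambda^2$ satisfies $(\lambda^1*1)(n)\ge\1_{(n,\Pi)=1}$ on $[X]$. So
\[
\nu_0:=(\lambda^0*1)(\lambda^1*1)=\lambda^0*\lambda^1*1
\]
is nonnegative on $[X]$, and is at least $1$ on the primes in $(X^{1/4},X]$.

\begin{Lemma}\label{le_mass}
There is an absolute constant $\kappa\in(0,1)$ such that, for large $X$,
\[
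\sigma:=e^{-\gamma_0}\frac{\log X}{\log z_1}\sum_d\frac{\lambda^1(d)}d\in[1,3-\kappa].
\]
\end{Lemma}
\begin{proof}
The elements of $\mathcal D$ have $O_s(1)$ prime factors. Thus replacing $p^*$ by $p$ in the definition affects only those $d$ for which some product $p_1\cdots p_{i-1}p_i^3$ is $\asymp_sD$. The sum of their reciprocals is $O_s(1/\log X)$. By Lemma \ref{le_sieve}(b), the contribution of $\lambda^+$ to $\sigma$ is therefore at most $3/(1-30\delta)+o(1)$. Taking mean values in (\ref{eq_buchstab}), we see that it is at least $\frac92e^{-\gamma_0}-o(1)>2$.

By Lemma \ref{le_sieve}(b) and Mertens' theorem, $\sum\lambda^2(d)/d\asymp\log z_1/\log X$, with constants independent of $\delta$ and $s$. The claim follows on taking first $\kappa_1$ and then $\delta$ small enough.
\end{proof}

\begin{Lemma}\label{le_regular}
For $R$ in the range (\ref{eq_R}), the function $\nu_0$ is regular.
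\end{Lemma}
\begin{proof}
\textbf{The term $\lambda^0*\lambda^2*1$.} We apply Proposition \ref{pr_II}. For $a$ we take the dyadic pieces of $\lambda^0*\chi_1*\dots*\chi_4$, which is supported on $[X^{1/2-8\varpi},X^{1/2-4\varpi+\delta}]$. For $\alpha_k$ we take the dyadic pieces of $\chi'_k$. Finally $\beta=\chi_5*\dots*\chi_j*\lambda^-$ is supported on $v\le X^{1/6+3x_j}\le X^{1/5}$.

\textbf{The term $\lambda^0*\lambda^+*1$.} Call the multiset $\{p^*:p\mid d\}$ the type of $d\mid\Pi$. The value $\lambda^+(d)$ depends only on the type, and $\log^{O_s(1)}X$ types occur in $\mathcal D$.

Each of them satisfies $p_1^*\cdots p_{i-1}^*(p_i^*)^2<D$ for every $i$. So it can be split into two types $\mathfrak t_1,\mathfrak t_2$ with products at most $X^{1/2-18\delta}$ and $X^{1/6-2\delta}$. To see this, distribute $p_1^*,p_2^*,\dots$ in order. If $p_i^*$ fitted into neither part, the preceding inequality would fail.

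On squarefree numbers, the convolution of the indicators of $\mathfrak t_1$ and $\mathfrak t_2$ is a positive integer multiple of the indicator of their union. By Proposition \ref{pr_I} and a dyadic decomposition, $(\lambda^0*\1_{\mathfrak t_1})*\1_{\mathfrak t_2}*1$ is regular.

What remains is a function $\lambda*1$, with $\lambda\ll X^\epsilon$ supported on multiples of $p^2$ for primes $z_1\le p<z$. It satisfies (\ref{N2}), because $\sum|\lambda(d)|/d\ll X^\epsilon/z_1$. It satisfies (\ref{N1}), because the sum of its absolute values over a reduced class in $[X]$ is $O(X^\epsilon(X/(Rz_1)+z))$.
\end{proof}

\subsection{Fourier coefficients}

\begin{proof}[Proof of Theorem \ref{th_tech}]
Let $\nu=(3-\kappa)\nu_0/\sigma$. Let $W$ be the product of the primes up to $w$, where $w$ is a large integer depending on $\eta$. Let $W\mid r$, $r\le X$ and $(b,r)=1$. Put
\[
V_r:=\prod_{p<z_1,\ p\nmid r}\Big(1-\frac1p\Big)=(1+o(1))\frac{e^{-\gamma_0}r}{\phi(r)\log z_1}.
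\]
Let $G$ be the indicator of the integers without prime factors below $z_1$. Then $G_{r,b}(0)=V_r$. For a reduced fraction with $q>1$, the coefficient $G_{r,b}(a/q)$ vanishes unless $(q,r)=1$, and then its modulus is at most $V_r/\phi(q)\le V_r/w$. By Lemma \ref{le_sieve}(a), the function $\lambda^0*1-G$ is nonnegative and has mean $O(e^{-s}V_r)$ on the class $b$. So all its coefficients are $O(e^{-s}V_r)$.

For $q<z_1$, the Chinese remainder theorem gives
\[
(\nu_0)_{r,b}(a/q)=(\lambda^0*1)_{r,b}(a/q)\sum_{(d,r)=1}\frac{\lambda^1(d)}d ,
\]
and dropping $(d,r)=1$ changes the last sum by $O(X^\epsilon/z_1)$. For $q\ge z_1$ we use (\ref{eq_coef}). Altogether,
\[
\nu_{r,b}(0)=\frac{(3-\kappa+O(e^{-s})+o(1))\,r}{\phi(r)\log X},\qquad
\nu_{r,b}(a/q)\ll\Big(e^{-s}+\frac1w\Big)\frac r{\phi(r)\log X}\quad(q>1).
\]
In the range (\ref{eq_R}), the theorem now follows from Lemma \ref{le_regular} and Proposition \ref{pr_major}, even with $\eta/2$ in place of $\eta$.

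If $R<X^{1/2-\delta}$, put $T=X^{1/2}/R$. Let $t\sim T$ be a prime not dividing $r$. A reduced class modulo $r$ consists of $t-1$ reduced classes modulo $rt$ and one further class, which contributes $O(X^{1+\epsilon}/(rT))$. So the estimate for $rt$ with $\eta/2$ implies the estimate for $r$ with $\eta$. Each exceptional $r$ therefore produces $\gg T/\log X$ exceptional moduli $rt\asymp X^{1/2}$. Each of these arises $O(1)$ times, as $t\ge X^\delta$. Hence there are $O(RX^{-c}\log X)$ exceptional $r$, and we decrease $c$.
\end{proof}

\section{Proofs of theorems}\label{sec_proofs}

\begin{proof}[Proof of Theorem \ref{th_main}]
Let $\eta$ be given by Lemma \ref{le_transfer}, with $\epsilon=\kappa/20$ and with $K$ the constant in Lemma \ref{le_restr}. Apply Theorem \ref{th_tech} with $X=2N$ and with $\eta/2$ in place of $\eta$. We may assume that $W$ is divisible by all primes up to $2/\eta$. Put $W_0=W\lceil2/\eta\rceil!$. These are all absolute constants. We halve $\delta$ and sum over dyadic ranges. Then the conclusion of Theorem \ref{th_tech} holds for the modulus $d=Wr$, for all but $O(RN^{-c})$ integers $r\le R$.

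Take such an $r$ satisfying (\ref{eq_hyp}), and let $n,b_1,b_2,b_3$ be as in the definition of an $N$-good modulus. Every class modulo an odd prime is a sum of three reduced classes, and $n$ is odd. So we can lift the $b_i$ to integers $a_i\in[d]$ with $(a_i,d)=1$ and
\[
n=a_1+a_2+a_3+dL,\qquad L\in\mathbb N .
\]
For $k\in[L]$ define
\[
f_i(k)=\frac{\phi(d)\log X}{(3-\kappa)d}\,\1_{dk+a_i\text{ is a prime}>X^{1/4}},\qquad
\nu_i(k)=\frac{\phi(d)\log X}{(3-\kappa)d}\,\nu(dk+a_i).
\]
Condition (ii) of Lemma \ref{le_transfer} holds by Theorem \ref{th_tech}, since $X/d\le3L$. Condition (iii) holds by Lemma \ref{le_restr}.

For (i), let $P\subset[L]$ be a progression of length at least $\eta L$. Its difference $q$ is at most $2/\eta$. So $dP+a_i$ is the intersection of an interval of length $dq|P|\gg\eta N$ with a reduced class modulo $dq$, and $\phi(dq)=q\phi(d)$. This class is a union of reduced classes modulo $W_0r$. By (\ref{eq_hyp}) and the prime number theorem, the mean of $f_i$ on $P$ is
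\[
\frac{1+O(c/\eta)+o(1)}{3-\kappa}\ge\frac13+\frac\kappa{20},
\]
provided that $c$ is small enough.

Lemma \ref{le_transfer} now gives $k_1+k_2+k_3=L$ with every $dk_i+a_i$ prime. These primes add up to $n$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th_beyond}]
By \cite[Theorem 1.1]{May}, there is an absolute constant $C$ such that, for $\delta_1>0$, $Q_1\le x^{1/10-3\delta_1}/\log^Cx$ and $Q_2\le x^{2/5+4\delta_1}\log^Cx$,
\[
\sum_{q_1\sim Q_1}\sum_{q_2\sim Q_2}\max_{(h,q_1q_2)=1}\Big|\pi(x;q_1q_2,h)-\frac{\pi(x)}{\phi(q_1q_2)}\Big|\ll\delta_1\pi(x)+\frac{x(\log\log x)^2}{\log^2x}.
\]
We use this with $\delta_1=11\delta/5$, $q_1=r_1$, $q_2=W_0r_2$ and $x=2iN/J$, where $1\le i\le J:=\lceil10/c\rceil$. It shows that, for all but $O(\delta R_1R_2)$ pairs, the error at each of these $J$ points is at most $c\pi(N)/(2\phi(W_0r_1r_2))$.

Between consecutive points $\pi(x)$ increases by less than $c\pi(N)/2$. So (\ref{eq_hyp}) holds for $r=r_1r_2$, by monotonicity. By the divisor bound, the exceptional moduli in Theorem \ref{th_main} account for $o(R_1R_2)$ pairs.
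\end{proof}

\begin{proof}[Proof of Theorem \ref{th_BV}]
The Bombieri--Vinogradov theorem gives $\sum_{r\le R}E_{W_0r}(2N)\ll N/\log^{A+1}N$. So (\ref{eq_hyp}) fails for $O(R/\log^AN)$ integers $r\le R$, and Theorem \ref{th_main} applies.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th_GRH}]
As in Postnikov's formula, we turn an additive phase into multiplicative characters. Let $W=\prod_{p\le w}p$ for a large fixed integer $w$, and put $d=Wr$, $X=2N$ and $K=X/d^2\gg_w\log^{14}X$. Let $L\asymp X/d$, $b\in[d]$ and $(b,d)=1$.

Given $\alpha$, write $\alpha d=a/q+\beta$ with $(a,q)=1$, $q\le K^{2/3}$ and $|\beta|\le1/(qK^{2/3})$. On the units modulo $qd^2$ expand
\[
g(n):=\1_{n\equiv b\Mod d}\,e\Big(\frac{a(n-b)}{qd^2}\Big)=\sum_\chi c_\chi\chi(n).
\]
Since $g(n(1+qdt))=g(n)e(abt/d)$, at most $\phi(qd)$ characters occur. As $\sum|c_\chi|^2=1/\phi(d)$, we get $\sum|c_\chi|\le q^{1/2}$. By GRH and partial summation,
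\[
\sum_{k\le L}\Lambda(dk+b)e(\alpha k)=c_{\chi_0}d\sum_{k\le L}e(\beta k/d)+O\big(q^{1/2}(1+|\beta|K)X^{1/2}\log^2X\big).
\]
The error is $O(LK^{-1/6}\log^2X)=o(L)$.

If $q=1$ and $d\mid a$, the main term is $\frac d{\phi(d)}\widehat{\1_{[L]}}(\alpha)$. In all other cases $\|\alpha\|\ge1/(2qd)$, so that $\widehat{\1_{[L]}}(\alpha)=o(L)$. In these cases $c_{\chi_0}=0$ unless $d\mid a$, and then $(q,d)=1$ and $|c_{\chi_0}|\le1/\phi(dq)\le1/(w\phi(d))$. Hence the function $f_b(k)=\frac{\phi(d)}d\log X\cdot\1_{dk+b\text{ is a prime}>X^{1/4}}$ on $[L]$ satisfies
\[
\|\widehat{f_b}-\widehat{\1_{[L]}}\|_\infty\ll L/w .
\]

The first assertion now follows as in the proof of Theorem \ref{th_main}, with $f_i=\nu_i=f_{a_i}$ and with (i) supplied by GRH.

For the second, let $L=\lfloor N/d\rfloor$. Every even class modulo $d$ lying above $b_1+b_2$ is a sum of reduced lifts $a_1,a_2$ of $b_1,b_2$. By Lemma \ref{le_restr},
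\[
\int_0^1\Big|\widehat{f_{a_1}}\widehat{f_{a_2}}-\widehat{\1_{[L]}}^2\Big|^2\ll(L/w)^{3/2}L^{3/2}.
\]
By Parseval's identity, each $k\in[L]$ for which $dk+a_1+a_2$ is not representable contributes $(k-1)^2$ to this integral. So there are $O(Lw^{-1/2})$ such $k$. Summing over at most $W$ classes gives $O(Nw^{-1/2}/r)$ exceptions, and $w$ is arbitrary.
\end{proof}

\end{document}
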